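\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\Nrad}{N_{\mathrm{rad}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The normalized Cauchy transform and Carleson's theorem]{Endpoint estimates for the normalized Cauchy transform and Carleson's theorem for Clark measures}
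\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the nontangential maximal function of the normalized Cauchy transform need not be bounded on $L^2(\mu)$, and that it is always of weak type $(1,1)$. This decides the two endpoint cases in a theorem of Poltoratski \cite{polt-max}. We also determine when Carleson's theorem holds for Clark measures. If $p>2$, the Taylor series of a function in the model space $K^p_\theta$ converges almost everywhere with respect to every Clark measure of $\theta$. If $p=2$, it can diverge at every point of the support of a Clark measure. The counterexamples adapt the scheme of rescaling and summing two-weight examples that Kakaroumpas \cite{kak} applied to the Reguera--Thiele weights. The convergence theorem rests on a two-weight estimate for sparse operators.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

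\section{Introduction and main results}

The subject of this paper is the boundary behavior of Cauchy integrals, and of their Taylor series, with respect to measures that may be singular. By a measure we mean a finite, positive, nonzero Borel measure, unless we call it complex. We write $m$ or $|\cdot|$ for normalized Lebesgue measure on the unit circle $\T$, and $\|\cdot\|_p$ for the norm of $L^p(m)$. The Cauchy and Poisson integrals of a complex measure $\nu$ on $\T$ are defined in the unit disc $\D$ by
\begin{equation*}
\cC\nu(z):=\int_{\T}\frac{d\nu(\xi)}{1-\bar\xi z},\qquad P\nu(z):=\int_{\T}\frac{1-|z|^2}{|\xi-z|^2}\,d\nu(\xi).
\end{equation*}
For a measure $\mu$ they are related by
\begin{equation}
\label{real part}
\re\cC\mu=\tfrac12\big(\mu(\T)+P\mu\big).
\end{equation}
If $\mu$ is singular, then $\cC\mu$ tends to infinity at $\mu$-almost every point, so $\cC(f\mu)$ obeys no estimate in $L^p(\mu)$. One considers instead the \emph{normalized Cauchy transform}
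\begin{equation*}
V_\mu f:=\frac{\cC(f\mu)}{\cC\mu},\qquad f\in L^1(\mu),
\end{equation*}
which for $\mu=m$ is the Riesz projection.

This operator is central to the theory of model spaces. For a nonconstant inner function $\theta$ and $1<p<\infty$, set $K^p_\theta:=H^p\cap\theta\overline{zH^p}$. The \emph{Clark measures} of $\theta$ are the singular measures $\mu_\alpha$, $\alpha\in\T$, given by
\begin{equation}
\label{Clark}
P\mu_\alpha=\frac{1-|\theta|^2}{|\alpha-\theta|^2}.
\end{equation}
Every singular probability measure $\mu$ is the Clark measure $\mu_1$ of the inner function $\theta=1-1/\cC\mu$, and Clark \cite{clark} proved that $V_\mu$ is then a unitary operator from $L^2(\mu)$ onto $K^2_\theta$. Accounts of this theory can be found in \cite{cmr} and \cite{polt-sar}.

For an analytic function $F(z)=\sum_{j\geq0}c_jz^j$ on $\D$ and $\xi\in\T$, we set
\begin{gather*}
S_nF(\xi):=\sum_{0\leq j<n}c_j\xi^j,\qquad S_*F(\xi):=\sup_{n}|S_nF(\xi)|,\\
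\Nrad F(\xi):=\sup_{0\leq r<1}|F(r\xi)|,\qquad NF(\xi):=\sup_{|z-\xi|<2(1-|z|)}|F(z)|.
\end{gather*}
The following two theorems are due to A. Poltoratski.

\begin{thm}[Poltoratski \cite{polt-bdry}]\label{thm: convergence}
Let $\mu$ be a singular probability measure on $\T$. If $f\in L^1(\mu)$, then $V_\mu f$ has nontangential limit $f(\xi)$ at $\mu$-almost every $\xi$. If $f\in L^2(\mu)$, then $S_nV_\mu f\to f$ in $L^2(\mu)$.
\end{thm}

\begin{thm}[Poltoratski \cite{polt-max}]\label{thm: maximal}
For every measure $\mu$ on $\T$, the operator $f\mapsto NV_\mu f$ is bounded on $L^p(\mu)$ for $1<p<2$, and from $L^2(\mu)$ into $L^{2,\infty}(\mu)$. For $p>2$ it is in general unbounded on $L^p(\mu)$.
\end{thm}

\subsection{Two questions and motivation for main results}

Theorem \ref{thm: maximal} extends the theorems of M. Riesz and Hardy--Littlewood to arbitrary measures. It leaves two endpoint estimates undecided.

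\begin{que}\label{q: endpoint}
Is $f\mapsto NV_\mu f$ bounded on $L^2(\mu)$ for every measure $\mu$? Is it bounded from $L^1(\mu)$ into $L^{1,\infty}(\mu)$?
\end{que}

Both estimates are true if the maximal function is measured with respect to $m$ instead of $\mu$, see Aleksandrov \cite{aleks-inner} and \cite{cmr}. Moreover, the boundary values of $V_\mu f$ do satisfy the $L^2(\mu)$ estimate \cite{polt-max}.

Theorem \ref{thm: convergence} expands every $f\in L^2(\mu)$ in a norm convergent series $\sum_{j\geq0}c_j\xi^j$, with $\sum|c_j|^2=\int|f|^2d\mu$. The Kaczmarz algorithm produces the same series, see Kwapie\'n--Mycielski \cite{km} and Herr--Weber \cite{hw}, and it serves as the Fourier series of $f$ with respect to $\mu$. It is Abel summable to $f$ at $\mu$-almost every point. For Lebesgue measure, much more than Abel summability is known.

\begin{thm}[Carleson \cite{carleson}, Hunt \cite{hunt}]\label{thm: CH}
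If $1<p<\infty$ and $F\in H^p$, then $\|S_*F\|_p\leq C(p)\|F\|_p$, and $S_nF$ converges $m$-almost everywhere.
\end{thm}

One is thus led to Lusin's problem for Clark measures.

\begin{que}\label{q: Lusin}
Let $\mu$ be a Clark measure of $\theta$, and let $F\in K^2_\theta$. Does $S_nF$ converge $\mu$-almost everywhere? If not, for which $p$ is this true for all $F\in K^p_\theta$?
\end{que}

There is good evidence for a positive answer. Aleksandrov's disintegration formula $\int_\T\mu_\alpha\,dm(\alpha)=m$ from \cite{aleks-mult} and Theorem \ref{thm: CH} show that, for a given $F\in K^2_\theta$, the series converges $\mu_\alpha$-almost everywhere for \emph{almost every} $\alpha$. Also, by Theorem \ref{thm: convergence} it converges at every atom of $\mu$. Neither argument applies to a prescribed continuous measure. To the best of our knowledge, Questions \ref{q: endpoint} and \ref{q: Lusin} have not been answered before.

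\subsection{Main results}

Our first result is that both questions have a negative answer at the exponent $2$. One example serves for both, and the function $f$ in it is continuous.

\begin{prop}\label{p: main}
Let $\psi:(0,\infty)\to(0,\infty)$ satisfy $\lim_{\lambda\to\infty}\psi(\lambda)=0$. There exist a compact set $E\subseteq\T$ with $|E|=0$, a probability measure $\mu$ supported on $E$, and a function $f\in C(\T)$, such that $F:=V_\mu f$ has the following properties.

(a) $S_*F(\xi)=\infty$ for every $\xi\in E$.

(b) $\mu(\{\Nrad F>\lambda\})\geq\psi(\lambda)\lambda^{-2}$ for all sufficiently large $\lambda$.
\end{prop}

If $\psi(\lambda)=1/\log\log\lambda$ for large $\lambda$, then $NF$ belongs neither to $L^2(\mu)$ nor to any Lorentz space $L^{2,q}(\mu)$ with $q<\infty$. Part (b) is optimal, because one always has $\mu(\{NV_\mu f>\lambda\})=o(\lambda^{-2})$ for $f\in L^2(\mu)$, see Remark \ref{r: little o}.

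Kahane and Katznelson \cite{kk} showed that on any given Lebesgue null set, the Fourier series of some continuous function diverges. In part (a) there is the further constraint that $F$ lie in the model space determined by $\mu$. The next result shows that this constraint rules out every bounded $F$.

\subsubsection{Investigating the other exponents}

For an arc $I\subseteq\T$ with center $\xi_I$, set $z_I:=(1-|I|)\xi_I$ and $\La\mu\Ra_I:=\mu(I)/|I|$. We count $\T$ as an arc, with $z_\T=0$.

\begin{prop}\label{p: Carleson}
Let $\theta$ be a nonconstant inner function, and let $\mu$ be a measure on $\T$ such that
\begin{equation}
\label{condition}
A:=\sup_I\,(1-|\theta(z_I)|)\La\mu\Ra_I<\infty,
\end{equation}
where $I$ ranges over all arcs. Let $2<p<\infty$ and $F\in K^p_\theta$. Then
\begin{equation}
\label{Carleson estimate}
\|S_*F\|_{L^p(\mu)}\leq C(p)\,(A+\mu(\T))^{1/p}\,\|F\|_p,
\end{equation}
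and $S_nF$ converges $\mu$-almost everywhere. Every Clark measure of $\theta$ satisfies \eqref{condition}, with $A$ bounded by an absolute constant.
\end{prop}

Thus Carleson's theorem holds for all Clark measures and all functions in $K^p_\theta$ if and only if $p>2$. For $p>2$, estimate \eqref{Carleson estimate} is a maximal form of the embedding $K^p_\theta\subseteq L^p(\mu_\alpha)$ due to Aleksandrov \cite{aleks-inner}.

Finally, the second half of Question \ref{q: endpoint} has a positive answer.

\begin{prop}\label{p: weak}
There is an absolute constant $C$ such that, for every measure $\mu$ and every complex measure $\nu$ on $\T$,
\begin{equation*}
\mu\left(\left\{N\left(\frac{\cC\nu}{\cC\mu}\right)>\lambda\right\}\right)\leq\frac{C\|\nu\|}{\lambda},\qquad\lambda>0.
\end{equation*}
In particular, $f\mapsto NV_\mu f$ is bounded from $L^1(\mu)$ into $L^{1,\infty}(\mu)$.
\end{prop}

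\section{Overview of the paper}

This section describes the proofs and states the lemmas behind Proposition \ref{p: main}. We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$. Parameters on which $C$ may depend are shown as subscripts.

\subsection{Recalling the strategy from \cite{kak}}

For every large $k$, Reguera and Thiele \cite{rt} build a weight $w_k$ by repeating one configuration inside each interval of the previous generation. They position its parts so that the contributions of about $k$ scales to the Hilbert transform do not cancel. Kakaroumpas \cite{kak} proved that, for $w_k$ and a companion weight $\sigma_k$, sparse square functions have two-weight $L^2$ norm $O(k^{1/2})$, whereas the norm of the Hilbert transform is at least of order $k$. He then multiplied $w_k$ by a power of $k$ that makes the first quantity bounded and leaves the second unbounded, and summed over $k$ as Reguera and Scurry \cite{rs} had done. One feature of his estimates is that the intervals of the construction satisfy a Carleson packing condition, uniformly in $k$, for $\sigma_k$ but not for $w_k$.

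We use the same three steps: examples with a large gap between two quantities, rescaling, and summation. Lack of cancellation over many scales will give part (a) of Proposition \ref{p: main}, and unequal packing will give part (b). That two-weight counterexamples can be carried over to model spaces was shown, for a different problem, by Nazarov and Volberg \cite{nv}.

Two changes are needed. First, we cannot choose two measures independently. The second one has to sit at the zeros of the Cauchy integral of the first. Second, divergence at every point requires the examples to be nested, rather than placed side by side.

\subsection{Two finite examples on the line}

\begin{df}\label{df: pattern}
A \emph{pattern} is a pair $(\rho,g)$, where $\rho$ is a probability measure on $\R$ with finite support $X$, and
\begin{equation*}
g(z)=\sum_{t\in\Lambda}\frac{a_t}{z-t}
\end{equation*}
for some real numbers $a_t$ and some finite set $\Lambda\subseteq\R\setminus X$ such that
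\begin{equation}
\label{zeros}
\int\frac{d\rho(x)}{x-t}=0,\qquad t\in\Lambda.
\end{equation}
For $x\in X$ and $s>0$ we set
\begin{equation*}
g_s(x):=\sum_{t\in\Lambda}\frac{a_te^{-ist}}{x-t},\qquad g^{\flat}(x):=\sup_{s>0}|g_s(x)|,\qquad g^*(x):=\sup_{y>0}|g(x+iy)|.
\end{equation*}
\end{df}

Both suprema are finite, and \eqref{zeros} implies $\int g\,d\rho=0$. Multiplying $g$ by a real constant gives another pattern. The next two lemmas are proved in Section \ref{s: patterns}.

\begin{lm}\label{l: pattern 1}
For every $R\geq1$ there is a pattern such that $|g|\leq1$ and $g^\flat>R$ on $X$.
\end{lm}

\begin{lm}\label{l: pattern 2}
For every $R\geq1$ there is a pattern such that $|g|\leq1$ on $X$ and
\begin{equation*}
\rho(\{g^*>\lambda\})\geq10^{-5}\lambda^{-2},\qquad 1\leq\lambda\leq R.
\end{equation*}
\end{lm}

\subsection{Rescaling and summation}\label{s: rescaling overview}

Let $\mu$ be a probability measure on $\T$ with finite support $Z$, let $f\in C(\T)$, and let $(\rho,g)$ be a pattern. For small $\eta>0$ the points $\xi e^{i\eta x}$, where $\xi\in Z$ and $x\in X$, are distinct. We replace each atom of $\mu$ by a copy of $\rho$ at scale $\eta$:
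\begin{equation*}
\mu^\eta:=\sum_{\xi\in Z}\sum_{x\in X}\mu(\{\xi\})\rho(\{x\})\,\delta_{\xi e^{i\eta x}}.
\end{equation*}
Adding a piecewise linear function to $f$, we obtain $f^\eta\in C(\T)$ with
\begin{equation*}
f^\eta(\xi e^{i\eta x})=f(\xi e^{i\eta x})+g(x),\qquad\|f^\eta-f\|_\infty\leq\max_X|g|.
\end{equation*}
Set $F^\eta:=V_{\mu^\eta}f^\eta$.

\begin{lm}\label{l: rescaling}
The following hold as $\eta\to0^+$.

(a) $\mu^\eta\to\mu$ and $f^\eta\mu^\eta\to f\mu$ weakly.

(b) For all $\xi\in Z$, $x\in X$ and $y>0$, we have $F^\eta(e^{-\eta y}\xi e^{i\eta x})\to f(\xi)+g(x+iy)$.

(c) For all $\xi\in Z$, $x\in X$ and $s>0$, with $n:=\lceil s/\eta\rceil$, we have
\begin{equation*}
\big|(f^\eta-S_nF^\eta)(\xi e^{i\eta x})\big|\to|g_s(x)|.
\end{equation*}
\end{lm}

This is proved in Subsection \ref{s: rescaling proof}. In Subsection \ref{s: summation} we apply it repeatedly, alternating between the two patterns. At step $k$ we multiply $g$ by $2^{-k}$. This makes the sum of the functions converge uniformly, while $R$ can be taken so large that the blow-up survives. Part (a) guarantees that later steps do not disturb earlier ones.

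\subsection{Investigating the other exponents}

To prove Proposition \ref{p: Carleson}, we dominate $S_*F$ at \emph{every} point of $\T$ by a sparse sum of mean oscillations. If $\La\mu\Ra_I$ is large, then $|\theta(z_I)|$ is close to $1$ by \eqref{condition}, and this forces functions in $K^p_\theta$ to have small oscillation on $I$. The gain is $\La\mu\Ra_I^{-\beta}$ for any $\beta<1-1/p$. Passing from $L^p(m)$ to $L^p(\mu)$ costs $\La\mu\Ra_I^{1/p}$, so the gain prevails when $p>2$. The details are in Subsections \ref{s: sparse}--\ref{s: Carleson proof}. Proposition \ref{p: weak} has an independent proof, given in Subsection \ref{s: weak}.

\section{The two patterns}\label{s: patterns}

\subsection{Blow-up of modulated sums}

Here we prove Lemma \ref{l: pattern 1}. We remove cancellation by placing the poles at rationally independent points. This device is familiar from proofs of Kolmogorov's divergence theorem, see for instance \cite{stein}.

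Fix an integer $L$ with $\log L>6R$, and let $X:=\{0,1,\ldots,L\}$. Choose $t_1,\ldots,t_L$, linearly independent over the rationals, with $|t_j-(j-\frac12)|<\frac16$. Expand
\begin{equation*}
\frac{\prod_{j=1}^L(z-t_j)}{\prod_{x\in X}(z-x)}=\sum_{x\in X}\frac{\rho_x}{z-x},\qquad\rho_x=\frac{\prod_{j=1}^L(x-t_j)}{\prod_{x'\in X\setminus\{x\}}(x-x')}.
\end{equation*}
The numerator and the denominator of $\rho_x$ each have $L-x$ negative factors, so $\rho_x>0$. Comparing both sides as $z\to\infty$ gives $\sum\rho_x=1$. Thus $\rho:=\sum\rho_x\delta_x$ is a probability measure, and \eqref{zeros} holds at $t_1,\ldots,t_L$. Set
\begin{equation*}
g(z):=\frac16\sum_{j=1}^L\frac{(-1)^j}{z-t_j}.
\end{equation*}

Let $x\in X$. On either side of $x$, the terms $(-1)^j/(x-t_j)$ alternate in sign, have modulus at most $3$, and decrease in modulus as $t_j$ moves away from $x$. Hence $|g(x)|\leq1$.

By Kronecker's theorem, the points $(e^{-ist_1},\ldots,e^{-ist_L})$, $s>0$, are dense in $\T^L$. On either side of $x$, the $l$-th nearest pole is at distance less than $l$. Therefore
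\begin{equation*}
g^\flat(x)=\frac16\sum_{j=1}^L\frac1{|x-t_j|}\geq\frac16\left(\sum_{l=1}^x\frac1l+\sum_{l=1}^{L-x}\frac1l\right)\geq\frac{\log L}{6}>R.
\end{equation*}
This proves Lemma \ref{l: pattern 1}.

\subsection{Blow-up of the maximal function}

Here we prove Lemma \ref{l: pattern 2}. The poles will approximate a Cantor set, and $\rho$ will have an atom in each gap. Pairs of measures of this kind were introduced by Lacey, Sawyer and Uriarte-Tuero \cite{lsu}, and Reguera and Scurry \cite{rs} used them to compare the Hilbert transform with the Hardy--Littlewood maximal function.

Fix an integer $L$ with $5^L>4R$. Let $\nu$ be the uniform probability measure on the set $\Lambda$ of the $2^L$ points $\sum_{l=1}^L\e_l10^{-l}$, where $\e_l=\pm1$, and set
\begin{equation*}
G(z):=\int\frac{d\nu(t)}{z-t}.
\end{equation*}
The function $x-G(x)$ increases from $-\infty$ to $+\infty$ on each of the $2^L+1$ components of $\R\setminus\Lambda$. Let $X$ be the set of its $2^L+1$ real zeros. A count of degrees shows that $z-G(z)$ has no other zeros. Hence
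\begin{equation}
\label{masses}
\frac{1}{z-G(z)}=\sum_{x\in X}\frac{\rho_x}{z-x},\qquad\frac1{\rho_x}=1+\int\frac{d\nu(t)}{(x-t)^2}.
\end{equation}
As before, $\rho:=\sum\rho_x\delta_x$ is a probability measure. The rational function in \eqref{masses} vanishes on $\Lambda$, so \eqref{zeros} holds. We take $g:=G/2$.

Since $\Lambda\subseteq[-\frac19,\frac19]$, we have $|G(x)|<1$ for real $x$ with $|x|>2$. Thus $X\subseteq[-2,2]$, and $|g(x)|=|x|/2\leq1$ for $x\in X$.

\begin{lm}\label{l: levels}
For every $l=1,\ldots,L$ there is a set $X_l\subseteq X$ with $\rho(X_l)\geq25^{-l}/28$, on which $g^*\geq5^l/4$.
\end{lm}

\begin{proof}
Fix signs $\e_1,\ldots,\e_{l-1}$, and set
\begin{equation*}
c:=\sum_{j=1}^{l-1}\e_j10^{-j},\qquad J:=\left[c-\tfrac12\,10^{-l},\,c+\tfrac12\,10^{-l}\right]\subseteq\left[-\tfrac19,\tfrac19\right].
\end{equation*}
The points of $\Lambda$ that begin with these signs form two clusters of mass $2^{-l}$ each, lying within $10^{-l}/9$ of $c-10^{-l}$ and $c+10^{-l}$ respectively. Their distance from any point of $J$ is between $\frac7{18}10^{-l}$ and $\frac{29}{18}10^{-l}$. The points of $\Lambda$ whose signs first differ from the given ones at an index $j<l$ have total mass $2^{-j}$, and their distance from $J$ is at least $10^{-j}$. In particular, $J\cap\Lambda=\emptyset$.

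At the right endpoint of $J$, the contribution of the two clusters to $G$ is at most
\begin{equation*}
5^l\left(\tfrac{18}{25}-\tfrac{18}{11}\right)<-\tfrac9{10}\,5^l.
\end{equation*}
The other points contribute at most $\sum_{j=1}^{l-1}5^j\leq5^l/4$ in modulus. So $x-G(x)$ is positive at the right endpoint of $J$. In the same way it is negative at the left endpoint. Thus $J$ contains a point $x\in X$, and \eqref{masses} gives
\begin{equation*}
\frac1{\rho_x}\leq1+\sum_{j=1}^{l-1}50^j+2\left(\frac{18}7\right)^250^l\leq14\cdot50^l.
\end{equation*}
Take $y:=10^{-l}$. Keeping only the two clusters and using $(29/18)^2<3$, we get
\begin{equation*}
|G(x+iy)|\geq\int\frac{y\,d\nu(t)}{(x-t)^2+y^2}\geq\frac{2\cdot2^{-l}}{4y}=\frac{5^l}{2}.
\end{equation*}
The $2^{l-1}$ choices of signs give disjoint intervals $J$. The corresponding points $x$ form the required set $X_l$.
\end{proof}

Let now $1\leq\lambda\leq R$, and let $l$ be the least integer with $5^l>4\lambda$. Then $1\leq l\leq L$ and $5^l\leq20\lambda$, so
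\begin{equation*}
\rho(\{g^*>\lambda\})\geq\rho(X_l)\geq\frac1{28\cdot400\,\lambda^2}\geq10^{-5}\lambda^{-2}.
\end{equation*}
This proves Lemma \ref{l: pattern 2}.

\begin{rem}
Let $\cS$ be the family of the concentric triples of all the intervals $J$ above. With $|I|$ denoting length, our estimates give
\begin{equation*}
\sum_{I\in\cS}\left(\frac{\nu(I)}{|I|}\right)^2\rho(I)\gtrsim\sum_{I\in\cS}\nu(I)=L.
\end{equation*}
The left-hand side is the testing sum for a sparse square function, as studied in \cite{kak}. It is large because every generation of $\cS$ carries the whole mass of $\nu$.
\end{rem}

\section{From the line to the circle}

In this section we prove Lemma \ref{l: rescaling} and deduce Proposition \ref{p: main}.

\subsection{A formula for the remainders}

For a probability measure $\mu$ on $\T$, define
\begin{equation*}
T_\mu f(\xi):=\bar\xi\left(f(\xi)-\int f\,d\mu\right).
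\end{equation*}
This operator acts on $C(\T)$, and it is a contraction on $L^2(\mu)$. For singular $\mu$ it is Clark's model of the backward shift \cite{clark}. We will need the identity
\begin{equation}
\label{remainder}
f(\xi)-S_nV_\mu f(\xi)=\xi^n\,T_\mu^nf(\xi),\qquad f\in C(\T),\quad\xi\in\T.
\end{equation}
To verify it, set $c_n:=\int T_\mu^nf\,d\mu$. Induction gives $T_\mu^nf(\xi)=\bar\xi^n\big(f(\xi)-\sum_{j<n}c_j\xi^j\big)$. Integrating against $\mu$, we find
\begin{equation*}
\widehat{f\mu}(n)=\sum_{j=0}^nc_j\,\widehat\mu(n-j),\qquad\text{where }\widehat\nu(n):=\int\bar\xi^n\,d\nu.
\end{equation*}
Since $\cC\nu(z)=\sum_{n\geq0}\widehat\nu(n)z^n$, the numbers $c_n$ are the Taylor coefficients of $V_\mu f$, and \eqref{remainder} follows.

\begin{lm}\label{l: powers}
Let $\mu$ be a probability measure on $\T$ with finite support $Z$.

(a) For every $f\in L^2(\mu)$, we have $\|T_\mu^nf\|_{L^2(\mu)}\to0$ as $n\to\infty$.

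(b) Let $\omega\in\T\setminus Z$ and $h_\omega(\xi):=(\xi-\omega)^{-1}$. Then, for all $n\geq1$,
\begin{equation*}
\|T_\mu^nh_\omega-\bar\omega^nh_\omega\|_{L^2(\mu)}\leq\sqrt n\,|\cC\mu(\omega)|.
\end{equation*}
\end{lm}

\begin{proof}
Write $T:=T_\mu$. Norms and inner products are those of $L^2(\mu)$.

(a) The space is finite dimensional, so it suffices to exclude eigenvalues of modulus $1$. Suppose $Tv=\gamma v$ with $|\gamma|=1$. Since $\|Tv\|^2=\|v\|^2-|\int v\,d\mu|^2$, we have $\int v\,d\mu=0$. Then $\bar\xi v=\gamma v$, so $v$ is supported on at most one atom. Its integral vanishes, hence $v=0$.

(b) Let $v_0(\xi):=\bar\xi$. We have $\bar\xi h_\omega=\bar\omega(h_\omega-v_0)$ and $\cC\mu(\omega)=1+\omega\int h_\omega\,d\mu$. Therefore $Th_\omega-\bar\omega h_\omega=-\bar\omega\,\cC\mu(\omega)v_0$, and
\begin{equation}
\label{Duhamel}
T^nh_\omega-\bar\omega^nh_\omega=-\cC\mu(\omega)\sum_{l=0}^{n-1}\bar\omega^{n-l}\,T^lv_0.
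\end{equation}
For every $v\in L^2(\mu)$ we have $\|v\|^2-\|T^*v\|^2=|\La v,v_0\Ra|^2$. Applying this to the vectors $(T^*)^lv$ and summing, we obtain $\sum_{l\geq0}|\La v,T^lv_0\Ra|^2\leq\|v\|^2$. By duality and the Cauchy--Schwarz inequality, the sum in \eqref{Duhamel} has norm at most $\sqrt n$.
\end{proof}

\subsection{Verification of the scaling limits}\label{s: rescaling proof}

We keep the notation of Subsection \ref{s: rescaling overview}. All limits are taken as $\eta\to0^+$, and constants in $O(\cdot)$ may depend on everything except $\eta$. The limit in part (c) is of the same type as the Zeno limit of a frequently projected unitary group \cite{ms}.

\begin{proof}[Proof (of Lemma \ref{l: rescaling})]
(a) This follows from the continuity of $f$ and from $\int g\,d\rho=0$.

(b) Fix $\xi\in Z$ and a complex number $z\notin X$. We evaluate Cauchy integrals at $\xi e^{i\eta z}$. At the atom $\xi e^{i\eta x'}$, the Cauchy kernel equals
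\begin{equation*}
\frac1{1-e^{i\eta(z-x')}}=\frac1{i\eta(x'-z)}+O(1).
\end{equation*}
At the atoms $\xi'e^{i\eta x'}$ with $\xi'\neq\xi$, it is $O(1)$. Hence
\begin{align}
\label{scaling 1}
i\eta\,\cC\mu^\eta(\xi e^{i\eta z})&=\mu(\{\xi\})\int\frac{d\rho(x')}{x'-z}+O(\eta),\\
\label{scaling 2}
i\eta\,\cC(f^\eta\mu^\eta)(\xi e^{i\eta z})&=\mu(\{\xi\})\int\frac{f(\xi)+g(x')}{x'-z}\,d\rho(x')+o(1).
\end{align}
Take $z:=x+iy$. The identity
\begin{equation*}
\frac1{(x'-t)(x'-z)}=\frac1{z-t}\left(\frac1{x'-z}-\frac1{x'-t}\right)
\end{equation*}
and \eqref{zeros} show that the integral in \eqref{scaling 2} is $f(\xi)+g(z)$ times the integral in \eqref{scaling 1}. The latter has positive imaginary part, so we may divide, and (b) follows.

(c) Write $T:=T_{\mu^\eta}$, and let $\|\cdot\|$ be the norm of $L^2(\mu^\eta)$. The masses of the atoms of $\mu^\eta$ do not depend on $\eta$. So a family of functions tends to zero in this norm if and only if its value at each atom does.

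First, we claim that $\|T^nf\|\to0$. For a fixed $l$, part (a) implies that $T^lf\to T_\mu^lf$ uniformly on $\T$. Since $T$ is a contraction and $n\to\infty$,
\begin{equation*}
\limsup_{\eta\to0^+}\|T^nf\|\leq\lim_{\eta\to0^+}\|T^lf\|=\|T_\mu^lf\|_{L^2(\mu)}.
\end{equation*}
Letting $l\to\infty$, we obtain the claim from Lemma \ref{l: powers}(a).

Next, for $\xi\in Z$ and $t\in\Lambda$, set
\begin{equation*}
\omega_{\xi,t}:=\xi e^{i\eta t},\qquad\varphi_{\xi,t}:=i\eta\xi\,h_{\omega_{\xi,t}}.
\end{equation*}
For small $\eta$ the point $\omega_{\xi,t}$ is not an atom of $\mu^\eta$. For all $\xi'\in Z$ and $x\in X$, we have
\begin{equation}
\label{limit kernel}
\varphi_{\xi,t}(\xi'e^{i\eta x})\to
\begin{cases}
(x-t)^{-1},&\xi'=\xi,\\
0,&\xi'\neq\xi.
\end{cases}
\end{equation}
Consequently, $\big\|f^\eta-f-\sum_{\xi,t}a_t\varphi_{\xi,t}\big\|\to0$.

By \eqref{zeros} and \eqref{scaling 1} with $z=t$, we have $\cC\mu^\eta(\omega_{\xi,t})=O(1)$. Lemma \ref{l: powers}(b) therefore gives
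\begin{equation*}
\|T^n\varphi_{\xi,t}-\bar\omega_{\xi,t}^{\,n}\varphi_{\xi,t}\|=O(\eta\sqrt n)=O(\sqrt\eta).
\end{equation*}
Combining these facts, and using once more that $T$ is a contraction, we get
\begin{equation*}
\bigg\|T^nf^\eta-\sum_{\xi\in Z}\sum_{t\in\Lambda}a_t\,\bar\xi^ne^{-in\eta t}\varphi_{\xi,t}\bigg\|\to0.
\end{equation*}
Since $n\eta\to s$, it follows from \eqref{limit kernel} that $T^nf^\eta(\xi e^{i\eta x})=\bar\xi^ng_s(x)+o(1)$. Identity \eqref{remainder} now yields (c).
\end{proof}

\subsection{Summing the singularities}\label{s: summation}

Consider pairs $(\mu,f)$, where $\mu$ is a probability measure on $\T$, $f\in C(\T)$ and $\|f\|_\infty\leq1$. On such pairs define the pseudometric
\begin{equation*}
d\big((\mu,f),(\mu',f')\big):=\sum_{j\geq0}2^{-j}\left(|\widehat\mu(j)-\widehat{\mu'}(j)|+|\widehat{f\mu}(j)-\widehat{f'\mu'}(j)|\right).
\end{equation*}
Weak convergence of both $\mu$ and $f\mu$ implies convergence in $d$. In turn, convergence in $d$ implies locally uniform convergence of both Cauchy integrals. Since $|\cC\mu|\geq\frac12$, it also implies locally uniform convergence of $V_\mu f$, and so uniform convergence of $S_nV_\mu f$ for every fixed $n$.

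\begin{proof}[Proof (of Proposition \ref{p: main})]
Choose numbers $2\leq\lambda_2<\lambda_4<\lambda_6<\cdots$, tending to infinity, such that for every even $k$
\begin{equation}
\label{choice}
\psi(\lambda)\leq10^{-5}\,4^{-k-1},\qquad\lambda\geq\lambda_k.
\end{equation}
For odd $k$, let $(\rho_k,g_k)$ be the pattern of Lemma \ref{l: pattern 1} with $R:=2^k(k+1)$. For even $k$, let it be the pattern of Lemma \ref{l: pattern 2} with $R:=2^{k+1}\lambda_{k+2}$. Let $X_k$ now denote the support of $\rho_k$.

We construct inductively pairs $(\mu_k,f_k)$, where $\mu_k$ has finite support $Z_k$, together with closed arcs $J^k_\zeta$ centered at the points $\zeta\in Z_k$, and numbers $d_k>0$ for $k\geq1$. We begin with $\mu_0:=\delta_1$, $f_0:=0$ and any closed arc $J^0_1$ centered at $1$.

Let $k\geq1$. Apply the operation of Subsection \ref{s: rescaling overview} to $(\mu_{k-1},f_{k-1})$ and the pattern $(\rho_k,2^{-k}g_k)$, and set
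\begin{equation*}
\mu_k:=\mu_{k-1}^\eta,\qquad f_k:=f_{k-1}^\eta,\qquad F_k:=V_{\mu_k}f_k.
\end{equation*}
Then $\|f_k-f_{k-1}\|_\infty\leq2^{-k}$, so $\|f_k\|_\infty\leq1$. By Lemma \ref{l: rescaling} we can take $\eta$ so small that
\begin{equation}
\label{closeness}
d\big((\mu_k,f_k),(\mu_l,f_l)\big)<d_l,\qquad1\leq l<k,
\end{equation}
and that every new atom $\zeta=\xi e^{i\eta x}$, where $\xi\in Z_{k-1}$ and $x\in X_k$, lies in the interior of $J^{k-1}_\xi$ and satisfies
\begin{align}
\label{odd}
|S_nF_k(\zeta)|&>k&&\text{for some }n=n(k,\zeta),\text{ if }k\text{ is odd},\\
\label{even}
|F_k(r\zeta)|&>2^{-k}g_k^*(x)-2&&\text{for some }r=r(k,\zeta)\in(0,1),\text{ if }k\text{ is even}.
\end{align}

These are finitely many strict inequalities. Hence we can choose $d_k>0$ and the arcs $J^k_\zeta$ so that they remain true, with the same $n$, $r$ and right-hand sides, after the following replacements: $\zeta$ by any point of $J^k_\zeta$, and $(\mu_k,f_k)$ by any pair at distance at most $d_k$ from it. Shrinking the arcs, we also arrange that they are pairwise disjoint, that $J^k_\zeta\subseteq J^{k-1}_\xi$, and that their union $E_k$ satisfies $|E_k|\leq2^{-k}$. This completes the inductive step.

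Set $E:=\bigcap_kE_k$, so that $|E|=0$. The functions $f_k$ converge uniformly to some $f\in C(\T)$ with $\|f\|_\infty\leq1$. For $l\geq k$ and $\zeta\in Z_k$, we have $\mu_l(J^k_\zeta)=\mu_k(\{\zeta\})$. Therefore the measures $\mu_l$ converge weakly to a probability measure $\mu$ on $E$, and
\begin{equation}
\label{limit masses}
\mu(J^k_\zeta)=\mu_k(\{\zeta\}),\qquad\zeta\in Z_k.
\end{equation}
Also $f_l\mu_l\to f\mu$ weakly. By \eqref{closeness}, the pair $(\mu,f)$ is at distance at most $d_k$ from $(\mu_k,f_k)$ for every $k\geq1$. Thus $F:=V_\mu f$ satisfies \eqref{odd} or \eqref{even}, according to the parity of $k$, throughout each arc $J^k_\zeta$.

For odd $k$ this gives $S_*F>k$ on $E_k$, which proves (a).

Let $k$ be even and $\lambda_k\leq\lambda\leq\lambda_{k+2}$. If $g_k^*(x)>2^{k+1}\lambda$, then the right-hand side of \eqref{even} exceeds $2\lambda-2\geq\lambda$. By \eqref{limit masses}, the arcs $J^k_\zeta$ that correspond to a given $x\in X_k$ have total $\mu$-measure $\rho_k(\{x\})$. Lemma \ref{l: pattern 2} and \eqref{choice} now give
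\begin{equation*}
\mu(\{\Nrad F>\lambda\})\geq\rho_k(\{g_k^*>2^{k+1}\lambda\})\geq10^{-5}\,4^{-k-1}\lambda^{-2}\geq\psi(\lambda)\lambda^{-2}.
\end{equation*}
This proves (b) for all $\lambda\geq\lambda_2$.
\end{proof}

\begin{rem}\label{r: little o}
The assumption $\psi(\lambda)\to0$ cannot be dropped. Let $\mu$ be any probability measure on $\T$, and let $f$ be Lipschitz. Since $|t-\xi|\leq2|t-r\xi|$ for $t,\xi\in\T$ and $0\leq r<1$, we have
\begin{equation*}
|V_\mu f(r\xi)-f(\xi)|\leq2\int\frac{|f(t)-f(\xi)|}{|t-r\xi|}\,d\mu(t)\leq4\operatorname{Lip}(f).
\end{equation*}
So $V_\mu f$ is bounded. Lipschitz functions are dense in $L^2(\mu)$, and Theorem \ref{thm: maximal} then shows that $\lambda^2\mu(\{NV_\mu f>\lambda\})\to0$ as $\lambda\to\infty$, for every $f\in L^2(\mu)$.
\end{rem}

\section{Investigating the other exponents}

In this section we prove Propositions \ref{p: Carleson} and \ref{p: weak}. For $u\in L^1(m)$ and an arc $I$, we write
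\begin{equation*}
Pu:=P(u\,m),\qquad\La u\Ra_I:=\frac1{|I|}\int_Iu\,dm,\qquad\osc(u,I):=\La|u-\La u\Ra_I|\Ra_I.
\end{equation*}
We denote by $3I$ the concentric arc of three times the length, or $\T$ if $|I|\geq\frac13$. The Poisson kernel at $z_I$ satisfies
\begin{equation}
\label{Poisson lower}
\frac{1-|z_I|^2}{|t-z_I|^2}\gtrsim
\begin{cases}
|I|^{-1},&t\in3I,\\
|I|\,|t-\xi_I|^{-2},&t\in\T\setminus3I.
\end{cases}
\end{equation}

\subsection{Sparse families}\label{s: sparse}

Dyadic arcs are the half-open arcs obtained from $\T$ by repeated bisection. We call a family $\cS$ of dyadic arcs \emph{sparse} if, for each $I\in\cS$, the maximal arcs of $\cS$ strictly contained in $I$ have total length at most $|I|/2$. In that case $\sum_{I\in\cS,\,I\subseteq J}|I|\leq2|J|$ for every dyadic arc $J$.

The next lemma is a standard relative of Lerner's formula \cite{lerner}. We need a version with no exceptional set, so we include its proof in the appendix.

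\begin{lm}\label{l: stopping}
For every $u\in L^1(m)$ there is a sparse family $\cS$ such that, for every dyadic arc $J$,
\begin{equation*}
|\La u\Ra_J-\La u\Ra_\T|\leq4\sum_{I\in\cS,\ I\supseteq J}\osc(u,I).
\end{equation*}
\end{lm}

We will also use the dyadic Carleson embedding theorem, see for instance \cite{treil}.

\begin{lm}[Carleson embedding theorem]\label{l: embedding}
Let $\tau$ be a measure on $\T$. Let $\mathcal F$ be a family of dyadic arcs of positive $\tau$-measure, such that $\sum_{I\in\mathcal F,\,I\subseteq J}\tau(I)\leq4\tau(J)$ for all dyadic arcs $J$. Then, for $1<q<\infty$ and $\varphi\geq0$,
\begin{equation*}
\sum_{I\in\mathcal F}\left(\frac1{\tau(I)}\int_I\varphi\,d\tau\right)^q\tau(I)\lesssim_q\int\varphi^q\,d\tau.
\end{equation*}
\end{lm}

Here is the two-weight estimate that we need. Sorting the arcs by density, as in its proof, is a common device in weighted theory, see \cite{lpr}.

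\begin{lm}\label{l: two weight}
Let $1<p<\infty$ and $\beta>1/p$. For every measure $\mu$ on $\T$, every sparse family $\cS$ and every nonnegative $h\in L^p(m)$,
\begin{equation*}
\bigg\|\sum_{I\in\cS}\frac{\La h\Ra_I}{\max(1,\La\mu\Ra_I)^\beta}\,1_I\bigg\|_{L^p(\mu)}\lesssim_{p,\beta}\|h\|_p.
\end{equation*}
\end{lm}

\begin{proof}
Arcs with $\mu(I)=0$ may be discarded. For $j\in\Z$, let $\cS_j$ consist of the arcs $I\in\cS$ with $2^j\leq\La\mu\Ra_I<2^{j+1}$. If $J\in\cS_j$, then
\begin{equation*}
\sum_{I\in\cS_j,\ I\subseteq J}\mu(I)\leq2^{j+1}\cdot2|J|\leq4\mu(J).
\end{equation*}
Passing to the maximal arcs of $\cS_j$ inside $J$, we get the bound $4\mu(J)$ for every dyadic arc $J$. So Lemma \ref{l: embedding} applies to $\cS_j$ both with $\tau=\mu$ and with $\tau=m$. Let $p':=p/(p-1)$. For $\varphi\geq0$, H\"older's inequality gives
\begin{align*}
\sum_{I\in\cS_j}\La h\Ra_I\int_I\varphi\,d\mu
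&\leq\bigg(2^{j+1}\sum_{I\in\cS_j}\La h\Ra_I^p|I|\bigg)^{1/p}\bigg(\sum_{I\in\cS_j}\left(\frac1{\mu(I)}\int_I\varphi\,d\mu\right)^{p'}\mu(I)\bigg)^{1/p'}\\
&\lesssim_p2^{j/p}\|h\|_p\|\varphi\|_{L^{p'}(\mu)}.
\end{align*}
The lemma follows by duality, since $\sum_{j\in\Z}2^{j/p}\max(1,2^j)^{-\beta}<\infty$.
\end{proof}

\subsection{Estimating oscillations}

The following lemma is the only place in the proof of \eqref{Carleson estimate} where membership in the model space is used. The idea of exploiting the smallness of $1-|\theta|$ at the price of a change of exponent comes from the embedding theorems for model spaces, see Aleksandrov \cite{aleks-emb}.

\begin{lm}\label{l: model oscillation}
Let $1<q_0<q_1<\infty$ and $\beta:=1/q_0-1/q_1$. For all $F\in K^{q_1}_\theta$ and $z\in\D$,
\begin{equation*}
\big(P(|F-F(z)|^{q_0})(z)\big)^{1/q_0}\lesssim_{q_0,q_1}(1-|\theta(z)|)^\beta\big(P(|F|^{q_1})(z)\big)^{1/q_1}.
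\end{equation*}
\end{lm}

\begin{proof}
We will use only that $F$ and $\theta\bar F$ belong to $H^{q_1}$. This property is preserved when $F$ and $\theta$ are composed with an automorphism of $\D$, so we may assume $z=0$. Multiplying $\theta$ by a unimodular constant, we may also assume $\theta(0)=1-\delta$, where $0<\delta\leq1$.

The function $\bar\theta F$ has no positive frequencies. Hence $F-F(0)$ is the projection of $(1-\bar\theta)F$ onto the positive frequencies. By the theorem of M. Riesz and H\"older's inequality,
\begin{equation*}
\|F-F(0)\|_{q_0}\lesssim_{q_0}\|1-\theta\|_{1/\beta}\,\|F\|_{q_1}.
\end{equation*}
The image of $m$ under $\theta$ is harmonic measure at $\theta(0)$, because $\int\theta^n\,dm=\theta(0)^n$ for $n\geq0$. Using $|1-\xi|\leq2|\xi-\theta(0)|$ and $1/\beta>1$, we obtain
\begin{equation*}
\int|1-\theta|^{1/\beta}\,dm=\int|1-\xi|^{1/\beta}\frac{1-\theta(0)^2}{|\xi-\theta(0)|^2}\,dm(\xi)\leq8\delta\int|1-\xi|^{1/\beta-2}\,dm(\xi)\lesssim_\beta\delta.
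\end{equation*}
Thus $\|1-\theta\|_{1/\beta}\lesssim_\beta\delta^\beta$, as required.
\end{proof}

The next lemma is the usual sharp function estimate for the Carleson operator, with a constant subtracted from $F$.

\begin{lm}\label{l: Carleson oscillation}
Let $1<q_0<\infty$, $F\in H^{q_0}$ and $u:=\sup_{n\geq0}|F-S_nF|$. Then, for every arc $I$,
\begin{equation*}
\osc(u,I)\lesssim_{q_0}\big(P(|F-F(z_I)|^{q_0})(z_I)\big)^{1/q_0}.
\end{equation*}
\end{lm}

\begin{proof}
Denote the right-hand side by $D$, and let $\Pi$ be the Riesz projection onto the nonnegative frequencies. Write $F-F(z_I)=G_1+G_2$, where $G_1$ is supported on $3I$ and $G_2$ on $\T\setminus3I$. Almost everywhere we have $|F-S_nF|=|\Pi(\bar\xi^nF)|$ and
\begin{equation*}
\Pi(\bar\xi^nF)=\Pi(\bar\xi^nG_1)+\Pi(\bar\xi^nG_2)+b_n,
\end{equation*}
where $b_0=F(z_I)$, and $b_n=0$ for $n\geq1$.

Since $|\Pi(\bar\xi^nG_1)|=|\Pi G_1-S_n\Pi G_1|$, Theorem \ref{thm: CH} and \eqref{Poisson lower} give
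\begin{equation*}
\Big\La\sup_n|\Pi(\bar\xi^nG_1)|\Big\Ra_I\lesssim_{q_0}|I|^{-1/q_0}\|G_1\|_{q_0}\lesssim D.
\end{equation*}
Almost everywhere on $I$, the function $\Pi(\bar\xi^nG_2)$ equals the absolutely convergent integral
\begin{equation*}
v_n(\xi):=\int_{\T\setminus3I}\frac{\bar t^{\,n}G_2(t)}{1-\bar t\xi}\,dm(t).
\end{equation*}
For $\xi\in I$, by \eqref{Poisson lower} and Jensen's inequality,
\begin{equation*}
|v_n(\xi)-v_n(\xi_I)|\lesssim\int_{\T\setminus3I}\frac{|I|\,|G_2(t)|}{|t-\xi_I|^2}\,dm(t)\lesssim D.
\end{equation*}
The constant $\gamma:=\sup_n|v_n(\xi_I)+b_n|$ is finite, and we have shown that $\La|u-\gamma|\Ra_I\lesssim_{q_0}D$. Finally, $\osc(u,I)\leq2\La|u-\gamma|\Ra_I$.
\end{proof}

\subsection{Carleson's theorem for $p>2$}\label{s: Carleson proof}

\begin{proof}[Proof (of Proposition \ref{p: Carleson})]
Dividing $\mu$ by $A+\mu(\T)$, we may assume that $\mu(\T)\leq1$ and $A\leq1$. Then, for all arcs $I$,
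\begin{equation*}
1-|\theta(z_I)|\leq\frac1{\max(1,\La\mu\Ra_I)}.
\end{equation*}
Since $p>2$, we can fix $1<q_0<q_1<p$, depending only on $p$, with
\begin{equation*}
\beta:=\frac1{q_0}-\frac1{q_1}>\frac1p.
\end{equation*}
Set $u:=\sup_{n\geq0}|F-S_nF|$ and $h:=(M(|F|^{q_1}))^{1/q_1}$, where $M$ is the Hardy--Littlewood maximal function on $\T$. By Theorem \ref{thm: CH} and the maximal theorem, $\|u\|_p+\|h\|_p\lesssim_p\|F\|_p$. Moreover, $P(|F|^{q_1})(z_I)\lesssim\inf_Ih^{q_1}$. Lemmas \ref{l: model oscillation} and \ref{l: Carleson oscillation} therefore yield
\begin{equation}
\label{oscillation gain}
\osc(u,I)\lesssim_p\frac{\La h\Ra_I}{\max(1,\La\mu\Ra_I)^\beta}.
\end{equation}

Since $S_0F=0$, we have $|S_nF|\leq2u$ almost everywhere with respect to $m$. Each $S_nF$ is continuous, so at every point $\xi$ the value $|S_nF(\xi)|$ is the limit of the averages of $|S_nF|$ over the dyadic arcs shrinking to $\xi$. Let $\cS$ be the family given by Lemma \ref{l: stopping} for $u$. Then, for \emph{every} $\xi\in\T$,
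\begin{equation*}
S_*F(\xi)\leq2\sup_{J\ni\xi}\La u\Ra_J\leq2\|u\|_1+8\sum_{I\in\cS}\osc(u,I)1_I(\xi),
\end{equation*}
where $J$ ranges over dyadic arcs. Estimate \eqref{Carleson estimate} follows from \eqref{oscillation gain} and Lemma \ref{l: two weight}.

We turn to convergence. The space $K^p_\theta$ is invariant under the backward shift, so it contains $F^{[l]}:=\bar\xi^l(F-S_lF)$ for every $l$. By the theorem of M. Riesz, $\|F^{[l]}\|_p\to0$ as $l\to\infty$. For every $l$ we have, everywhere on $\T$,
\begin{equation*}
\limsup_{n,n'\to\infty}|S_nF-S_{n'}F|\leq2S_*F^{[l]}.
\end{equation*}
Applying \eqref{Carleson estimate} to $F^{[l]}$, we see that the left-hand side vanishes $\mu$-almost everywhere.

Finally, for a Clark measure $\mu_\alpha$, \eqref{Clark} and \eqref{Poisson lower} give
\begin{equation*}
\La\mu_\alpha\Ra_I\lesssim P\mu_\alpha(z_I)\leq\frac2{1-|\theta(z_I)|}.
\end{equation*}
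This is \eqref{condition} with an absolute constant.
\end{proof}

\subsection{The weak type $(1,1)$ estimate}\label{s: weak}

We reduce Proposition \ref{p: weak} to the following classical fact about quotients of Poisson integrals. Its proof is recalled in the appendix.

\begin{lm}\label{l: Poisson quotient}
Let $\mu$ and $\tau$ be measures on $\T$. Let $\Omega$ be the set of all $\xi\in\T$ for which there is $z\in\D$ with $|z-\xi|<2(1-|z|)$ and $P\mu(z)\leq P\tau(z)$. Then $\mu(\Omega)\leq2^9\tau(\T)$.
\end{lm}

For $\mu=m$, the argument below is a well-known proof of Kolmogorov's weak type inequality, see \cite{cmr}.

\begin{proof}[Proof (of Proposition \ref{p: weak})]
Splitting $\nu$ into four parts, we may assume that it is positive and nonzero. Set $a:=\cC\nu$ and $b:=\cC\mu$. By \eqref{real part} both functions have positive real part on $\D$, and hence so does
\begin{equation*}
\Phi:=\left(\frac1b+\frac\lambda a\right)^{-1}.
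\end{equation*}
By Herglotz's theorem, $\re\Phi=P\tau$ for a measure $\tau$ with
\begin{equation*}
\tau(\T)=\Phi(0)\leq\frac{a(0)}\lambda=\frac{\|\nu\|}\lambda.
\end{equation*}
At any point where $|a|>\lambda|b|$, we have $|\Phi|\geq|b|/2$, and therefore
\begin{equation*}
P\tau=|\Phi|^2\re\frac1\Phi\geq\frac{|b|^2}4\re\frac1b=\frac{\re b}4\geq\frac{P\mu}8.
\end{equation*}
Lemma \ref{l: Poisson quotient}, applied to $\mu$ and $8\tau$, gives $\mu(\{N(a/b)>\lambda\})\leq2^{12}\|\nu\|/\lambda$.
\end{proof}

\section{Appendix}

\subsection{A stopping time construction}

We prove Lemma \ref{l: stopping}. Put $\T$ in $\cS$. Whenever $I\in\cS$, add to $\cS$ the maximal dyadic arcs $I'\subseteq I$ with
\begin{equation*}
\La|u-\La u\Ra_I|\Ra_{I'}>2\osc(u,I),
\end{equation*}
and call them the children of $I$. They are proper subarcs of $I$, of total length at most $|I|/2$. So $\cS$ is sparse.

If a dyadic arc $J\subseteq I$ is not contained in a child of $I$, then $|\La u\Ra_J-\La u\Ra_I|\leq2\osc(u,I)$. If $J$ is a child of $I$, then its dyadic parent fails the stopping condition, and so $|\La u\Ra_J-\La u\Ra_I|\leq4\osc(u,I)$. For an arbitrary dyadic arc $J$, we add these estimates along the finite chain of arcs of $\cS$ that contain $J$. This gives the lemma.

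\subsection{Quotients of Poisson integrals}

We prove Lemma \ref{l: Poisson quotient}. Let $\xi\in\Omega$, let $z$ be as in the definition of $\Omega$, and set $r:=|z|$. Then $|z-r\xi|<3(1-r)$, so for $t\in\T$ the numbers $|t-z|$ and $|t-r\xi|$ differ by a factor of at most $4$. Thus the Poisson kernels at $z$ and at $r\xi$ differ by a factor of at most $16$, and
\begin{equation*}
P\mu(r\xi)\leq2^8P\tau(r\xi).
\end{equation*}
Each nonempty strict superlevel set of the Poisson kernel at $r\xi$ is either $\T$ or an open arc centered at $\xi$. By the layer cake formula, one of these sets $I$ satisfies $\mu(I)\leq2^8\tau(I)$.

The set $\Omega$ is open. Any compact subset of it is covered by finitely many such sets $I$, and in a minimal subcover no point belongs to more than two of them. Hence the $\mu$-measure of that compact subset is at most $2^9\tau(\T)$. The lemma follows by inner regularity.

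\end{document}
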